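\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=0.95in,vmargin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks[2]
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bH}{\mathbb H}
\newcommand{\bV}{\mathbb V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\gS}{\mathfrak S}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dG}{\mathrm d\Gamma}
\renewcommand{\d}{\,\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\hv}{\widehat v}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
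\newtheorem{remark}[theorem]{Remark}
\makeatletter
\renewcommand{\paragraph}{\@startsection{paragraph}{4}{\z@}{0.8\baselineskip}{-0.5em}{\normalfont\bfseries}}
\makeatother

\title[Gibbs measures from Gibbs states with fractional Bessel interactions]{Derivation of Gibbs measures from Gibbs states with fractional Bessel interactions: the full range in two dimensions and the absolutely continuous range in three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We obtain the Hartree Gibbs measure with interaction $\hv_\beta(k)=\br k^{-\beta}$ as the limit of the grand-canonical Bose gas with the same interaction, for every $\beta>0$ on $\T^2$ and every $\beta>\frac12$ on $\T^3$. The relative free energy and all reduced density matrices converge. The previously known range was $\frac32<\beta\le2$ on $\T^2$. The three-dimensional range contains the Yukawa potential, and its threshold is sharp: for $\beta\le\frac12$ the centered relative free energy diverges, whatever the chemical potential. The estimates are uniform in the potential and also reach the endpoint $\beta=0$ in two dimensions. They give the $\Phi^4_2$ measure from dilute gases with interaction range as small as $\exp(-\lambda^{-1+\delta})$, where $\lambda$ is the inverse temperature.
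\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\paragraph{Background and motivation.}
Near its critical temperature, a weakly interacting Bose gas is described by a classical random field distributed according to a nonlinear Gibbs measure. For regular pair potentials in dimensions two and three this was proved in \cite{LNR21,FKSS22}, following \cite{LNR15,FKSS17}. The classical measures exist for much more singular potentials, and the natural test family is given by the Bessel kernels
\[
v_\beta(x)=\sum_{k\in\Z^d}\br k^{-\beta}e^{ik\cdot x},\qquad \br k=(1+|k|^2)^{1/2},\qquad\beta>0.
\]
For $\beta<d$ the kernel behaves like $|x|^{\beta-d}$ at the origin, and $v_\beta\to\delta_0$ as $\beta\downarrow0$. The associated Hartree measure has a density with respect to the Gaussian free field for all $\beta>0$ when $d=2$, and precisely for $\beta>\frac12$ when $d=3$ \cite{OOT24,Bri22}. Nam, Zhu and Zhu \cite{NZZ26} derived it from the quantum Gibbs state for $d=2$ and $\frac32<\beta\le2$, and noted that smaller exponents seem to need new arguments. Here we derive it whenever it has such a density, that is, for
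\[
\beta>\frac{d-2}2,\qquad d\in\{2,3\}.
\]

\paragraph{The quantum model and the derivation problem.}
On the bosonic Fock space we consider the Gibbs state of
\[
\lambda\sum_j(1-\Delta_j)+\lambda^2\sum_{i<j}v(x_i-x_j)-\kappa_\lambda\lambda\cN+E_\lambda ,
\]
where $\kappa_\lambda$ and $E_\lambda$ are explicit first-order counterterms. The potential is not truncated. We show that, as $\lambda\downarrow0$, the free energy relative to the ideal gas and the rescaled reduced density matrices converge to their classical counterparts. Theorem~\ref{thm:main} is the statement for Bessel kernels. It follows from Theorem~\ref{thm:general}, where $v$ may depend on $\lambda$.

\paragraph{Why the problem is delicate.}
The classical field lives at distances larger than the thermal length $\lambda^{1/2}$, whereas a singular potential also acts below that length. In three dimensions this short-range part contributes an energy of order $\lambda^{\beta/2-1}$, which diverges for $\beta<2$ and has to be computed up to $o(1)$. Second-order perturbation theory predicts an error $\lambda^{\beta-1/2}$, so no power of $\lambda$ can be wasted if $\beta$ is to approach $\frac12$. In addition, the renormalized interaction is not bounded below uniformly in $\lambda$, and regions of high density have to be excluded first.

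\paragraph{Relation to previous works.}
The closest result is \cite{NZZ26}. Earlier, Sohinger \cite{Soh22} treated unbounded potentials, including $L^p$ with $p>1$ for $d=2$ and $p>3$ for $d=3$, but for a modified ensemble and with a $\lambda$-dependent truncation of the potential. Bounded potentials of shrinking range $\varepsilon$ lead to local field theories \cite{FKSS25,NZZ25,JR25,CKRT26,Lia26b}. The best range we know of for $\Phi^4_2$ is that of Liang \cite{Lia26b}, namely $\varepsilon=\lambda^a$ with $a<\frac12$, which stops short of the dilute regime. Corollary~\ref{cor:phi4} allows every $a>0$, and exponentially small $\varepsilon$ as well.

We use several existing ideas. The variational framework and the use of lower symbols come from \cite{LNR15,LNR21}. The upper symbol of the free state is the basis of \cite{Lia26a,Lia26b}. Feynman--Kac comparisons of kernels appear in \cite{LNR21,FKSS22,Lia26b}, and the positive high-frequency block of the interaction is also discarded in \cite{NZZ26}. Controlling a short-range potential with kinetic energy goes back to Dyson \cite{Dys57,LY01}; doing so with the high momenta only is due to \cite{LSS05,Sei08}. Our classical stability bound is a variant of the arguments in \cite{BG20,OOT24}. The new ingredient is the estimate of Section~\ref{sec:HF}, which bounds the whole high-frequency remainder by a small multiple of the relative entropy. No correlation inequality or commutator estimate is needed.

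\begin{remark}[What is not covered]
For $d=3$ and $0<\beta\le\frac12$ we prove only that the centered relative free energy diverges. Whether the density matrices converge to those of the singular measures of \cite{OOT24,Bri22} is left open. For $d=2$ we do not treat $\log(1/\varepsilon)\gtrsim\lambda^{-1}$, where scattering is expected to change the coupling constant.
\end{remark}

\section{Setting and main result}

\subsection{Many-body framework}
Let $d\in\{2,3\}$. We give $\T^d=(\R/2\pi\Z)^d$ its Haar \emph{probability} measure and write $|x|$ for the distance to $0$. The functions $e_p(x)=e^{ip\cdot x}$ form an orthonormal basis of $L^2(\T^d)$, and $u_p=\br{e_p,u}$, $\hv(k)=\br{e_k,v}$. Put $h=1-\Delta$ and $h(p)=\br p^2$. On $\bigoplus_{n\ge0}L^2_{\rm sym}((\T^d)^n)$ let $\cN$ be the number operator and
\[
\bH_0=\lambda\dG(h),\qquad Z_0=\Tr e^{-\bH_0},\qquad\Gamma_0=Z_0^{-1}e^{-\bH_0}.
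\]
A state $\Gamma=\bigoplus_n\Gamma_n$ has reduced density matrices $\Gamma^{(k)}=\sum_{n\ge k}\binom nk\Tr_{k+1\to n}\Gamma_n$. We write $\gS^p$ for the Schatten classes and $\cH$ for the quantum or classical relative entropy. The latter does not increase under channels, including measurements and state preparations, and satisfies Pinsker's inequality $\|\Gamma-\Gamma'\|_{\gS^1}^2\le2\cH(\Gamma,\Gamma')$; see \cite{OP93}.

Set $L=1+|\log\lambda|$ and
\[
c_\lambda(p)=\frac{\lambda}{e^{\lambda h(p)}-1}\le\frac{e^{-\lambda h(p)/2}}{h(p)},\qquad
\rho_\lambda=\sum_pc_\lambda(p)\lesssim\begin{cases}L,&d=2,\\ \lambda^{-1/2},&d=3.\end{cases}
\]
Note that $c_\lambda(p)\uparrow h(p)^{-1}$ as $\lambda\downarrow0$. Fix independent standard complex Gaussians $\xi=(\xi_p)_{p\in\Z^d}$. For $c:\Z^d\to[0,\infty)$ let $u_c=\sum_pc(p)^{1/2}\xi_pe_p$, with law $\mu_c$. The Gaussian free field is $\mu_0:=\mu_{1/h}$. Computing mode by mode gives the coherent-state representation
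\begin{equation}\label{eq:coh}
\Gamma_0=\int|\Omega(u)\rangle\langle\Omega(u)|\d\mu_{c_\lambda}(u),\qquad
\Omega(u)=e^{-\|u\|_2^2/2\lambda}\bigoplus_{n\ge0}\frac{u^{\otimes n}}{\sqrt{\lambda^nn!}}.
\end{equation}

\subsection{Renormalized interaction, Hamiltonian, and Gibbs state}
Let $0\le v\in L^1(\T^d)$ be even and let $m\in\R$. With $\sigma_\lambda(p)=\sum_k\hv(k)c_\lambda(p+k)$, define
\begin{equation}\label{eq:W}
W=\bV-\kappa_\lambda\lambda\cN+E_\lambda,\qquad\bV=\lambda^2\sum_{i<j}v(x_i-x_j),
\end{equation}
where
\[
\kappa_\lambda=\hv(0)\rho_\lambda+\sigma_\lambda(0)-m,\qquad
E_\lambda=\kappa_\lambda\rho_\lambda-\tfrac12\hv(0)\rho_\lambda^2-\tfrac12\sum_p\sigma_\lambda(p)c_\lambda(p).
\]
Thus $\kappa_\lambda$ removes the direct term and the exchange term at zero momentum, and $E_\lambda$ is chosen so that $\Tr(W\Gamma_0)=0$. The operator $\bH_0+W$ is a form sum in each sector. We put
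\[
Z_\lambda=\Tr e^{-\bH_0-W},\qquad\Gamma_\lambda=Z_\lambda^{-1}e^{-\bH_0-W}.
\]
For the potentials below $Z_\lambda$ is finite for small $\lambda$, by Lemma~\ref{lem:crude} or because $\inf v_\beta>0$. Every state $\Gamma'$ with finite expectations of $\bH_0$ and $\bV$ satisfies
\begin{equation}\label{eq:var}
\cH(\Gamma',\Gamma_\lambda)=\cH(\Gamma',\Gamma_0)+\Tr(W\Gamma')+\log\frac{Z_\lambda}{Z_0}.
\end{equation}
Taking $\Gamma'=\Gamma_0$ gives $Z_\lambda\ge Z_0$.

\subsection{Classical Gibbs measure and main result}
Let
\[
V(u)=\frac12\iint v(x-y)|u(x)|^2|u(y)|^2\d x\d y,\qquad M_\theta(u)=\sum_p\theta(p)|u_p|^2 .
\]
Wick ordering with covariance $c$ is the operator $e^{-\Delta_c}$, where $\Delta_c=\sum_pc(p)\partial_{u_p}\partial_{\bar u_p}$. We define the centered random variable
\[
D[v,\theta,c]=\bigl(e^{-\Delta_c}(V+M_\theta)\bigr)(u_c).
\]
For non-summable $c$ this means the $L^2$ limit of finite truncations; see Section~\ref{sec:classical}. The limiting measure is
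\begin{equation}\label{eq:nu}
\d\nu=z^{-1}e^{-D}\d\mu_0,\qquad D=D[v,\theta,1/h],\qquad
\theta(p)=m+\sum_k\hv(k)\Bigl(\frac1{h(p+k)}-\frac1{h(k)}\Bigr),
\end{equation}
with $z=\E e^{-D}$. Formally, $D$ is $\frac12\iint v(x-y)\,\wick{|u(x)|^2}\,\wick{|u(y)|^2}$ with a mass and an energy counterterm.

\begin{theorem}[Main result]\label{thm:main}
Let $v=gv_\beta$ with $g>0$, and use $m=m_\lambda$ in \eqref{eq:W}. Suppose that $\beta>\frac{d-2}2$ and $m_\lambda\to m\in\R$. Then $z<\infty$, and the following hold as $\lambda\downarrow0$.
\begin{enumerate}
\item $-\log(Z_\lambda/Z_0)\to-\log z$.
\item For every $k\ge1$,
\[
k!\lambda^k\Gamma_\lambda^{(k)}\longrightarrow\int|u^{\otimes k}\rangle\langle u^{\otimes k}|\d\nu(u)
\]
in $\gS^2$. If $d=2$, the convergence holds in $\gS^p$ for every $p>1$.
\end{enumerate}
If instead $d=3$ and $0<\beta\le\frac12$, then $-\log(Z_\lambda/Z_0)\to-\infty$ for every choice of real numbers $m_\lambda$.
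\end{theorem}

The model of \cite{NZZ26} has $d=2$, $g=(2\pi)^{-2}$ and the interaction
\[
W^{\rm re}=\bV-\tfrac12\hv(0)\lambda^2\cN(\cN-1)+\tfrac12\hv(0)(\lambda\cN-\rho_\lambda)^2 .
\]
Write $Z^{\rm re}_\lambda$ and $\Gamma_\lambda^{\rm re}$ for the corresponding partition function and Gibbs state.

\begin{corollary}[The normalization of \cite{NZZ26}]\label{cor:NZZ}
Let $v=gv_\beta$ with $\beta>d-2$. Then (1) and (2) hold for $e^{\Tr(W^{\rm re}\Gamma_0)}Z_\lambda^{\rm re}$ and $\Gamma_\lambda^{\rm re}$, with $m=\sum_k\hv(k)/h(k)$. If $d=2$, or if $d=3$ and $\beta>2$, they hold for $Z_\lambda^{\rm re}$ and $\Gamma^{\rm re}_\lambda$ with $D$ replaced by $\frac12\iint v(x-y)\,\wick{|u(x)|^2}\,\wick{|u(y)|^2}\d x\d y$.
\end{corollary}

In particular, the main theorem of \cite{NZZ26} holds as stated for all $\beta>0$. Our proof uses only the following properties of the potential.

\begin{definition}[Admissible interactions]\label{def:adm}
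Fix $A\ge1$ and $\delta\in(0,\frac12)$, and set
\[
(q,\alpha)=(\lambda^{-1+\delta},0)\ \text{ if }d=2,\qquad(q,\alpha)=(6,\tfrac12+\delta)\ \text{ if }d=3,\qquad q'=\frac q{q-1}.
\]
The pair $(v,m)$ is admissible at $\lambda$ if $v\ge0$, $\hv\ge0$, $A^{-1}\le\hv(0)\le A$, $|m|\le A$, and:
\begin{itemize}
\item for $d=2$: $\|v\|_{q'}\le A$, and $v\ge A^{-1}\varepsilon^{-2}\1_{\{|x|\le\varepsilon\}}$ for some $\varepsilon\in(0,1]$;
\item for $d=3$: $\|v(\cdot+y)-v\|_1\le A|y|^\alpha$ for all $y$, and there is a continuous $\underline v\le v$ of positive type with $\underline v(0)\le A\lambda^{(\alpha-3)/2}$ and $\int(v-\underline v)\le A\lambda^{\alpha/2}$.
\end{itemize}
\end{definition}

\begin{theorem}[General interactions]\label{thm:general}
Let $(v_\lambda,m_\lambda)$ be admissible at $\lambda$ for all small $\lambda$, with fixed $A$ and $\delta$. Suppose that $m_\lambda\to m$ and $\hv_\lambda(k)\to\hv(k)$ for every $k$. Define $\nu$ by \eqref{eq:nu}, which involves $v$ only through $\hv$. Then $z<\infty$, and (1) and (2) of Theorem~\ref{thm:main} hold.
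\end{theorem}

\begin{corollary}[$\Phi^4_2$ from a dilute gas]\label{cor:phi4}
Let $0\ne w\in C_c(\R^2)$ be nonnegative and of positive type. Let $v_\lambda$ be the periodization of $\varepsilon^{-2}w(\cdot/\varepsilon)$, where $\varepsilon=\varepsilon(\lambda)\to0$ and $\varepsilon\ge\exp(-\lambda^{-1+\delta})$ for some $\delta\in(0,\frac12)$. If $m_\lambda\to m$, then (1) and (2) hold with
\[
D=\frac g2\int\wick{|u|^4}+m\int\wick{|u|^2},\qquad g=(2\pi)^{-2}\int_{\R^2}w .
\]
\end{corollary}

\paragraph{Strategy of proof.}
We cut off the momenta slightly above the thermal scale, where the ideal gas has almost no particles. The kinetic energy above the cutoff is then controlled by the relative entropy $S=\cH(\Gamma_\lambda,\Gamma_0)$. Section~\ref{sec:apriori} bounds the third moment of the coarse-grained density linearly in $S$. In Section~\ref{sec:HF} these two quantities absorb the high-frequency part of $W$, at the cost $\lambda^{\delta/3}(1+S)$. The remaining part has an exact classical symbol, which gives the lower bound on the free energy in Section~\ref{sec:free}. A mixture of coherent states gives the matching upper bound and is therefore close to $\Gamma_\lambda$ in relative entropy. Section~\ref{sec:den} transfers this closeness to the density matrices.

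\paragraph{Conventions.}
Unless stated otherwise, $(v,m)$ is admissible, $\lambda$ is small, and constants depend only on $A$, $\delta$ and fixed parameters such as moment orders. For $t\ge1$ the pair $(tv,tm)$ is admissible with constant $tA$, and its interaction is $tW$. We have $\hv(k)\lesssim\br k^{-\alpha}$; for $d=3$ take $y=\pi k/|k|^2$ in Definition~\ref{def:adm}. We write $\br{\,\cdot\,}_\lambda$ for expectation in $\Gamma_\lambda$.

\section{A priori estimates}\label{sec:apriori}

Fix a smooth radial $\chi:\R^d\to[0,1]$, equal to $1$ on $\{|\cdot|\le1\}$ and to $0$ on $\{|\cdot|\ge2\}$. Define
\[
K=\lceil\lambda^{-1/2}L\rceil,\quad P=\chi(-i\nabla/K),\quad Q=1-P,\quad Q'=\1_{\{|-i\nabla|>K/2\}},\quad T=\lambda\dG(hQ').
\]
The operators $P$ and $Q$ are not projections. Since $\lambda K^2\ge L^2$,
\begin{equation}\label{eq:T}
\dG(Q')\le T,\qquad\lambda\dG(-\Delta Q^2)\le T,\qquad
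\Tr e^{-\bH_0+T/2}=Z_0\prod_{|p|>K/2}\bigl(1+e^{-\lambda h(p)/2}\bigr)\le2Z_0 .
\end{equation}
We use two forms of the Sobolev inequality on a cube $B$ of side comparable to $1/J$, where $f_B$ denotes the mean of $f$:
\begin{align}
\|f\|_{L^q(B)}&\lesssim\sqrt q\,J^{d/2-d/q}\bigl(J^{-1}\|\nabla f\|_{L^2(B)}+\|f\|_{L^2(B)}\bigr),\label{eq:sob}\\
|B|^{-1/q}\|f-f_B\|_{L^q(B)}&\lesssim\sqrt q\,\|\nabla f\|_{L^2(B)}\qquad(d=2).\label{eq:sob2}
\end{align}
For $d=2$ the constants are independent of $q\ge2$, by \cite[Lemmas 7.12 and 7.16]{GT01}.

\subsection{A rough lower bound on the interaction}
Let $Z(t)=\Tr e^{-\bH_0-tW}$ and
\[
S_0=L^4\quad(d=2),\qquad S_0=\lambda^{\alpha/2-1}\quad(d=3).
\]

\begin{lemma}[Rough stability]\label{lem:crude}
We have $W+\lambda^\delta T\ge-CS_0$. Consequently, $Z_0\le Z(t)\le2e^{C_tS_0}Z_0$ for each fixed $t\ge1$.
\end{lemma}

\begin{proof}
The second claim follows from the first, applied to $(tv,tm)$, together with \eqref{eq:T} and the min-max principle.

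\smallskip\noindent\textbf{Step 1. Three dimensions.}
Write $x=\lambda\cN$ and $a=\int\underline v$, so that $a\ge(2A)^{-1}$. Since $\underline v$ is of positive type, $\bV\ge\frac a2x^2-\frac\lambda2\underline v(0)x$. By rearrangement,
\[
\sup_p\sigma_\lambda(p)\lesssim\sum_k\br k^{-\alpha}c_\lambda(k)\lesssim\lambda^{(\alpha-1)/2}.
\]
The quantities $\lambda\underline v(0)$ and $(\hv(0)-a)\rho_\lambda$ obey the same bound. Hence
\[
W\ge\frac a2(x-\rho_\lambda)^2-C\lambda^{(\alpha-1)/2}(x+\rho_\lambda)\ge-C\lambda^{\alpha/2-1}.
\]

\smallskip\noindent\textbf{Step 2. Two dimensions.}
Here $|\kappa_\lambda|\lesssim L$, $|E_\lambda|\lesssim L^2$, $\lambda K^2\lesssim L^2$ and $\bV\ge0$. It therefore suffices to show that, for a large constant $C_0$,
\begin{equation}\label{eq:super}
\bV+\lambda^\delta T\gtrsim\lambda^2n^2\qquad\text{in each sector with }n\ge C_0K^2 .
\end{equation}
Let $J=\lfloor\sqrt{n/2}\rfloor\ge K$ and $J_\varepsilon=\lceil2\pi\sqrt2/\varepsilon\rceil$.

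Suppose first that $J_\varepsilon\le J$. Divide $\T^2$ into $J_\varepsilon^2$ equal squares, which have diameter at most $\varepsilon$. At least $n^2J_\varepsilon^{-2}-n\ge\frac12n^2J_\varepsilon^{-2}$ ordered pairs of particles share a square. Each contributes at least $A^{-1}\varepsilon^{-2}$ to $\sum_{i\ne j}v(x_i-x_j)$, and \eqref{eq:super} follows.

Otherwise divide $\T^2$ into $J^2$ equal squares, which have diameter greater than $\varepsilon$. For such a square $B$ and $y\in B$, the set $U=\{x\in B:|x-y|\le\varepsilon\}$ has $|U|\gtrsim\varepsilon^2$. The two bounds on $v$ in Definition~\ref{def:adm} imply $\varepsilon^{-2/q}\lesssim1$. Let $f\in H^1(\T^2)$ and split $f=Pf+Qf$. Apply H\"older's inequality and \eqref{eq:sob2} to $Qf$, and the embedding $H^2\subset L^\infty$ to $Pf$. This gives
\[
\frac1{|U|}\int_U|f-f_B|^2\lesssim\mathcal E_B:=q\|\nabla Qf\|_{L^2(B)}^2+\|\nabla Pf\|^2_{L^2(B)}+J^{-2}\|\nabla^2Pf\|^2_{L^2(B)}.
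\]
With the Poincar\'e inequality we get
\[
J^2\int_B|f|^2\lesssim|f_B|^2+\mathcal E_B\lesssim\int_Bv(x-y)|f(x)|^2\d x+\mathcal E_B .
\]
Moreover $\sum_B\mathcal E_B\lesssim q\|\nabla Qf\|_2^2+K^2\|f\|_2^2$.

Use this in the variable $x_i$, for each square containing another particle, with $y$ the position of one such particle. Then sum over $i$. In every configuration at least $n-J^2\ge n/2$ particles share their square with another one, so
\[
J^2n\lesssim\lambda^{-2}\bV+q\lambda^{-1}T+K^2n .
\]
Since $J^2\gtrsim n\ge C_0K^2$ and $\lambda q=\lambda^\delta$, this proves \eqref{eq:super}.
\end{proof}

In particular $\bH_0+W\ge\frac12\bH_0-CS_0$, so $\br{\bH_0}_\lambda$ and $\br{\bV}_\lambda$ are finite. With $S=\cH(\Gamma_\lambda,\Gamma_0)$, the Gibbs variational principle for $\bH_0-T/2$ and \eqref{eq:T} give
\begin{equation}\label{eq:TS}
\br T_\lambda\le2S+2 .
\end{equation}

\subsection{Bounds on the local density}
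Let $\PP_\lambda$ and $\PP_0$ be the laws of the particle configuration in $\Gamma_\lambda$ and $\Gamma_0$. Let $\Gamma_{\lambda,t}$ be the Gibbs state of $\bH_0+tW$.

\begin{lemma}[Interpolation in the coupling constant]\label{lem:FK}
For every event $\mathcal A$, every $t>1$ and every $k\ge1$,
\begin{align}
\PP_\lambda(\mathcal A)&\le\bigl(Z(2)/Z_0\bigr)^{1/2}\,\PP_0(\mathcal A)^{1/2},\label{eq:FK1}\\
\|\Gamma_\lambda^{(k)}\|_{\gS^2}&\le\bigl(Z(t)/Z_0\bigr)^{1/t}\,\|\Gamma_0^{(k)}\|_{\gS^2}^{1-1/t}\,\|\Gamma_{\lambda,t}^{(k)}\|_{\gS^2}^{1/t}.\label{eq:FK2}
\end{align}
\end{lemma}

\begin{proof}
In each sector $W$ is an integrable multiplication operator that is bounded below. The Feynman--Kac formula \cite[Section 6]{Sim05} writes the bosonic kernel of $e^{-\bH_0-tW}$ as the integral of $\exp(-t\int_0^1W(\omega_\tau)\d\tau)$ against a positive measure on paths $\omega$ that does not depend on $t$. By H\"older's inequality, these kernels satisfy $G_1\le G_0^{1-1/t}G_t^{1/t}$ pointwise. Again by H\"older's inequality, this bound survives partial traces, sums over $n$ with nonnegative weights, integration of the diagonal over $\mathcal A$, and $L^2$ norms. Finally use $Z_\lambda\ge Z_0$.
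\end{proof}

Divide $\T^d$ into $K^d$ equal cubes $B$, and let $n_B$ be the number of particles in $B$. Define
\[
\varrho=\lambda K^d\sum_Bn_B\1_B,\qquad Y=\|\varrho\|_{L^3}\ge\|\varrho\|_{L^1}=\lambda\cN .
\]

\begin{proposition}[Third moment of the density]\label{prop:Y}
There is $Y_1=CL^2S_0$ such that, for all $j\ge1$,
\begin{equation}\label{eq:Ytail}
\br{Y^j\1_{\{Y>Y_1\}}}_\lambda\le C_j\lambda^{10},\qquad\br{(\lambda\cN)^j}_\lambda\le C_jY_1^j .
\end{equation}
Moreover,
\begin{equation}\label{eq:Y3}
\br{Y^3}_\lambda\lesssim L^{12}\lambda^{3-3d/2}+L^6S_0^2(1+S).
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1. The free state.}
By \eqref{eq:coh}, under $\PP_0$ the configuration is a Poisson process of intensity $|u|^2/\lambda$, conditionally on $u=u_{c_\lambda}$. Let $\bar n_B=\lambda^{-1}\int_B|u|^2$. Then $\E[e^{n_B}\mid u]\le e^{2\bar n_B}$, and by conditional independence
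\[
\Xi:=\sum_B(n_B-2\bar n_B-d\log K)_+\qquad\text{satisfies}\qquad\E e^\Xi\le(1+K^{-d})^{K^d}\le e .
\]
By Jensen's inequality on each cube and the triangle inequality,
\[
Y\le2\|u\|_6^2+d\lambda K^d\log K+\lambda K^{2d/3}\,\Xi .
\]
We have $\E\|u\|_6^6=6\rho_\lambda^3$. Since $c_\lambda\le1/h$ and $H^1\subset L^6$, the map $\xi\mapsto\|u_{c_\lambda}\|_6$ is Lipschitz on $\ell^2$ with a constant independent of $\lambda$. Gaussian concentration and $\lambda K^{2d/3}\lesssim L^2$ now give
\begin{equation}\label{eq:freetail}
\PP_0(Y>Y_0+CL^2y)\le Ce^{-y}\quad(y\ge0),\qquad Y_0:=CL^4\lambda^{1-d/2}\lesssim L^2S_0 .
\end{equation}

\smallskip\noindent\textbf{Step 2. The interacting state.}
Lemma~\ref{lem:crude}, \eqref{eq:FK1} and \eqref{eq:freetail} yield $\PP_\lambda(Y>CL^2(S_0+y))\le Ce^{-y}$. Since $S_0\ge L^4$, this implies \eqref{eq:Ytail} when the constant in $Y_1$ is large enough.

Next, $\cH(\PP_\lambda,\PP_0)\le S$. The entropy inequality $\int F\d\PP_\lambda\le\cH(\PP_\lambda,\PP_0)+\log\int e^F\d\PP_0$ and \eqref{eq:freetail} therefore give $\br{(Y-Y_0)_+}_\lambda\lesssim L^2(1+S)$. Insert this in
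\[
Y^3\le8Y_0^3+2Y_1^2(Y-Y_0)_++Y^3\1_{\{Y>Y_1\}}
\]
to obtain \eqref{eq:Y3}.
\end{proof}

\section{Control of the high-frequency remainder}\label{sec:HF}

The low-frequency interaction is
\[
W_P=\bV_P-\kappa_\lambda\lambda\dG(P^2)+E_\lambda,\qquad\bV_P=\lambda^2\sum_{i<j}P_iP_jv(x_i-x_j)P_iP_j .
\]
The purpose of this section is the following estimate.

\begin{theorem}[High-frequency remainder]\label{thm:HF}
We have $\br{W-W_P}_\lambda\ge-C\lambda^{\delta/3}(1+S)$.
\end{theorem}

\subsection{Local norms and an off-diagonal estimate}
Let $\eta_M(x)=K^d(1+K|x|)^{-M}$. For $M>d$ we have $\int\eta_M\lesssim1$ and $\eta_M*\eta_M\lesssim\eta_M$. The convolution kernel of $P$ is $O(\eta_M)$ for every $M$. For $w\in L^{q'}$ set
\[
w^\circ(x)=\Bigl(K^d\int_{|y|\le11/K}|w(x+y)|^{q'}\d y\Bigr)^{1/q'},\qquad w^*=\eta_{d+1}*w^\circ .
\]
The cubes $B$ have diameter less than $11/K$. If $x_B$ is the center of $B$, the definitions give
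\begin{gather}
\|w(\cdot-y)\|_{L^{q'}(B)}\lesssim K^{-d/q'}w^*(x_B-y),\qquad w^*(x+y)\le(1+K|y|)^{d+1}w^*(x),\label{eq:mod}\\
\|w^*\|_1\lesssim\|w^\circ\|_1\lesssim\|w\|_{q'},\qquad\|w^*\|_t\lesssim\|w\|_t\quad(t\ge q').\label{eq:wnorm}
\end{gather}
Put $R=(1+P)/2$.

\begin{lemma}[Off-diagonal estimate]\label{lem:off}
Let $\varphi,\psi$ be functions of $(x,X)\in\T^d\times(\T^d)^n$, with $X=(x_1,\dots,x_n)$. Let the index $0$ refer to the variable $x$, and put $\Phi(x,X)=\sum_jw^*(x-x_j)$. Then, uniformly in $n$,
\[
\Bigl|\sum_{j=1}^n\bigl\langle Q_0\varphi,\,R_jw(x-x_j)P_jP_0\psi\bigr\rangle\Bigr|\lesssim\sqrt q\,K^{-1}\|\nabla_xQ_0\varphi\|_2\,\|\Phi\psi\|_2 .
\]
\end{lemma}

\begin{proof}
Let $\zeta=\eta_{3d+3}$, and let $\zeta_j$ denote convolution with $\zeta$ in $x_j$. Fix a cube $B$ and put $a(y)=w^*(x_B-y)$. By \eqref{eq:mod}, $\zeta*a\lesssim a$ and $\zeta*a^2\lesssim a^2$. Also
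\[
\sup_{x\in B}|P_0\psi(x,X)|\lesssim G(X):=\int\zeta(x_B-x')|\psi(x',X)|\d x' .
\]
For fixed $x$, the one-body operator $Rw(x-\cdot)P$ has the kernel
\[
\tfrac12w(x-y)P(y-y')+\tfrac12\int P(y-y'')w(x-y'')P(y''-y')\d y'' .
\]
By Minkowski's inequality, \eqref{eq:mod} and $|P(\cdot)|\lesssim\eta_{4d+4}$, the $L^{q'}(B)$ norm in $x$ of this kernel is at most $CK^{-d/q'}a(y)\zeta(y-y')$. Hence, for every $X$,
\begin{equation}\label{eq:FB}
\Bigl\|\sum_jR_jw(x-x_j)P_jP_0\psi\Bigr\|_{L^{q'}_x(B)}\lesssim K^{-d/q'}F_B(X),\qquad F_B:=\sum_ja(x_j)\,\zeta_jG .
\end{equation}
Let $\Sigma=\sum_la(x_l)$. The Cauchy--Schwarz inequality gives $F_B^2\lesssim\Sigma\sum_ja(x_j)\zeta_j(G^2)$. The bounds on $\zeta*a$ and $\zeta*a^2$ give $\zeta_j(a(x_j)\Sigma)\lesssim a(x_j)\Sigma$. Therefore
\[
\int F_B^2\d X\lesssim\int\Sigma^2G^2\d X\lesssim\iint\eta_{d+1}(x_B-x')\,|\Phi\psi|^2(x',X)\d x'\d X ,
\]
where the last step uses \eqref{eq:mod} again. Summing over the cubes, we get $K^{-d}\sum_B\|F_B\|_2^2\lesssim\|\Phi\psi\|_2^2$.

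Now apply H\"older's inequality in $x\in B$, using \eqref{eq:sob} for $Q_0\varphi$ and \eqref{eq:FB} for the other factor. The Cauchy--Schwarz inequality in $(B,X)$ then bounds the left side of the lemma by
\[
C\sqrt q\,\bigl(K^{-1}\|\nabla_xQ_0\varphi\|_2+\|Q_0\varphi\|_2\bigr)\Bigl(K^{-d}\sum_B\|F_B\|_2^2\Bigr)^{1/2}.
\]
Finally $\|Q_0\varphi\|_2\le K^{-1}\|\nabla_xQ_0\varphi\|_2$, because $Q$ vanishes on $|p|\le K$.
\end{proof}

\begin{lemma}[Splitting of the potential]\label{lem:split}
Let $d=3$. Then $v=v^\flat+v^\sharp\in L^{6/5}$, where $v^\flat$ has Fourier support in $\{|k|\le K/2\}$ and
\[
\|(v^\sharp)^*\|_1\lesssim K^{-\alpha},\qquad\|(v^\flat)^*\|_{3/2}\lesssim K^{1-\alpha}.
\]
\end{lemma}

\begin{proof}
For $l\in\Z$ let $K_l=2^lK/4$ and $v_l=[\chi(-i\nabla/K_l)-\chi(-i\nabla/K_{l-1})]v$. This multiplier has a kernel of mean zero at scale $1/K_l$. The translation bound on $v$ thus gives $\|v_l\|_1\lesssim K_l^{-\alpha}$. Put
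\[
v^\flat=\hv(0)+\sum_{l\le0}v_l,\qquad v^\sharp=\sum_{l\ge1}v_l .
\]
Bernstein's inequality gives $\|v_l\|_{6/5}\lesssim K_l^{1/2-\alpha}$ and $\|v_l\|_{3/2}\lesssim K_l^{1-\alpha}$. Since $\frac12<\alpha<1$, we get $v\in L^{6/5}$ and, by \eqref{eq:wnorm}, the bound on $v^\flat$.

For $l\ge1$ write $v_l=v_l*\phi_l$, where $\phi_l$ is the kernel of $\chi(-i\nabla/2K_l)$. We have $\phi_l^\circ\lesssim K^{5/2}K_l^{1/2}$ everywhere, and $\phi_l^\circ(x)\lesssim K_l^3(1+K_l|x|)^{-4}$ for $|x|>22/K$. Hence $\|\phi_l^\circ\|_1\lesssim2^{l/2}$. Minkowski's inequality gives $v_l^\circ\le|v_l|*\phi_l^\circ$, so
\[
\|(v^\sharp)^*\|_1\lesssim\sum_{l\ge1}2^{l/2}K_l^{-\alpha}\lesssim K^{-\alpha}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:HF}}
\textbf{Step 1. Reduction to the cross term.}
Let $\Pi=P_iP_j$ and $v_{ij}=v(x_i-x_j)$. Since $(1-\Pi)v_{ij}(1-\Pi)\ge0$,
\[
v_{ij}-\Pi v_{ij}\Pi\ge(1-\Pi)v_{ij}\Pi+\Pi v_{ij}(1-\Pi).
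\]
We also have $1-\Pi=Q_iR_j+R_iQ_j$. Therefore
\[
\br{\bV-\bV_P}_\lambda\ge-2|\mathcal C(v)|,\qquad\mathcal C(w):=\lambda^2\Bigl\langle\sum_{i\ne j}Q_iR_jw(x_i-x_j)P_jP_i\Bigr\rangle_\lambda .
\]
All terms are finite by Lemma~\ref{lem:off}. The remaining part of $W-W_P$ is small, since by \eqref{eq:T} and \eqref{eq:TS}
\[
|\kappa_\lambda|\lambda\br{\dG(1-P^2)}_\lambda\lesssim\lambda^{1/2}(1+S).
\]

\smallskip\noindent\textbf{Step 2. A bound by the third moment.}
By \eqref{eq:mod}, $\sum_jw^*(x-x_j)\lesssim\lambda^{-1}(w^**\varrho)(x')$ whenever $x$ and $x'$ lie in the same cube. H\"older's and Young's inequalities give
\begin{align}
\sum_i\Bigl(\sum_jw^*(x_i-x_j)\Bigr)^2&\lesssim\lambda^{-3}\int\varrho\,(w^**\varrho)^2\le\lambda^{-3}\|w^*\|_1^2Y^3,\label{eq:L3}\\
\sup_x\sum_jw^*(x-x_j)&\lesssim\lambda^{-1}\|w^*\|_{3/2}Y.\label{eq:sup}
\end{align}
Apply Lemma~\ref{lem:off} with $x=x_i$ and with $\varphi=\psi$ an eigenfunction of $\Gamma_\lambda$. Sum over $i$ and over the eigenfunctions by the Cauchy--Schwarz inequality. With \eqref{eq:T} and \eqref{eq:L3} we obtain
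\begin{equation}\label{eq:C}
|\mathcal C(w)|\lesssim\sqrt q\,K^{-1}\|w^*\|_1\br T_\lambda^{1/2}\br{Y^3}_\lambda^{1/2}.
\end{equation}

If $d=2$, take $w=v$. Then $\sqrt q\,K^{-1}\le\lambda^{\delta/2}$ and $\|v^*\|_1\lesssim1$. By \eqref{eq:TS} and \eqref{eq:Y3}, $|\mathcal C(v)|\lesssim\lambda^{\delta/2}L^7(1+S)$, which finishes this case.

If $d=3$, take $w=v^\sharp$. Lemma~\ref{lem:split} gives
\[
|\mathcal C(v^\sharp)|\lesssim L^6\lambda^{(1+\alpha)/2}\bigl(\lambda^{-3/4}+\lambda^{\alpha/2-1}\bigr)(1+S)=L^6(\lambda^{\delta/2}+\lambda^\delta)(1+S).
\]

\smallskip\noindent\textbf{Step 3. Small momentum transfers for $d=3$.}
The Fourier support of $v^\flat$ implies $Q_iv^\flat(x_i-x_j)=Q_iv^\flat(x_i-x_j)Q_i'$. So we may apply Lemma~\ref{lem:off} with $\varphi$ an eigenfunction and $\psi=Q_i'\varphi$. The function
\[
\overline\Phi_i=\sup_x\sum_{j\ne i}(v^\flat)^*(x-x_j)
\]
does not depend on $x_i$, and hence commutes with $Q_i'$. By \eqref{eq:sup}, $\overline\Phi_i\le C\lambda^{-1}K^{1-\alpha}Y$. Separate the cases $\overline\Phi_i\le C\lambda^{-1}K^{1-\alpha}Y_1$ and its complement, on which $Y>Y_1$. Then \eqref{eq:T}, \eqref{eq:TS} and \eqref{eq:Ytail} give
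\[
\Bigl\langle\sum_i\overline\Phi_i^2Q_i'\Bigr\rangle_\lambda\lesssim\lambda^{-2}K^{2-2\alpha}\Bigl(Y_1^2\br T_\lambda+\br{\cN Y^2\1_{\{Y>Y_1\}}}_\lambda\Bigr)\lesssim\lambda^{-2}K^{2-2\alpha}Y_1^2(1+S).
\]
Consequently
\[
|\mathcal C(v^\flat)|\lesssim\lambda^2K^{-1}\bigl(\lambda^{-1}\br T_\lambda\bigr)^{1/2}\Bigl\langle\sum_i\overline\Phi_i^2Q_i'\Bigr\rangle_\lambda^{1/2}\lesssim\lambda^{1/2}K^{-\alpha}Y_1(1+S)\lesssim\lambda^\delta L^2(1+S).
\]
This completes the proof.\qed

\section{Quantum free energy}\label{sec:free}

\subsection{Classical estimates}\label{sec:classical}
Fix $r=1-\delta/8$ and $s=1-\delta/16$. Let
\[
\|(v,\theta)\|_*^2=\sum_k\hv(k)^2\omega(k)^2+\sum_p\theta(p)^2\br p^{-4r},\qquad\omega(k)=\sum_p\br p^{-2r}\br{p+k}^{-2r}\lesssim\br k^{d-4r}.
\]
We have $V(u)=\frac12\sum_{k,p,l}\hv(k)\bar u_{p+k}\bar u_{l-k}u_lu_p$. Thus $\|(v,\theta)\|_*$ bounds the Hilbert--Schmidt norms of the coefficient tensors of $V$ and $M_\theta$ on $H^r$.

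If $c(p)\lesssim\br p^{-2r}$, it follows that $D[v,\theta,c]$ is a well-defined sum of elements of the fourth and second Wiener chaoses. On a sum of finitely many chaoses, scalar or Hilbert-space valued, all $L^j$ norms with $1\le j<\infty$ are equivalent \cite[Chapter 5]{Jan97}. Comparing coefficient tensors therefore gives
\begin{equation}\label{eq:lip}
\|D[v,\theta,c]-D[v',\theta',c']\|_{L^j}\lesssim\|(v-v',\theta-\theta')\|_*+\sup_p\br p^r\bigl|c(p)^{1/2}-c'(p)^{1/2}\bigr|
\end{equation}
whenever the $*$-norms are bounded and $c,c'\lesssim\br p^{-2r}$.

For rapidly decreasing $c$, put $\rho_c=\sum_pc(p)$ and $\sigma_c(p)=\sum_k\hv(k)c(p+k)$. Direct differentiation gives
\begin{equation}\label{eq:wick}
e^{-\Delta_c}(V+M_\theta)=V+M_{\theta-\hv(0)\rho_c-\sigma_c}+\tfrac12\hv(0)\rho_c^2+\sum_p\bigl(\tfrac12\sigma_c(p)-\theta(p)\bigr)c(p).
\end{equation}
In particular, with $\theta_\lambda(p)=m+\sigma_\lambda(p)-\sigma_\lambda(0)$,
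\begin{equation}\label{eq:F}
F(u):=V(u)-\kappa_\lambda\|u\|_2^2+E_\lambda=e^{-\Delta_{c_\lambda}}(V+M_{\theta_\lambda})(u).
\end{equation}
We write $D_\lambda=F(u_{c_\lambda})=D[v,\theta_\lambda,c_\lambda]$ and $z_\lambda=\E e^{-D_\lambda}$. By Jensen's inequality $z_\lambda\ge1$.

\begin{lemma}[Convergence of the classical interaction]\label{lem:theta}
For admissible pairs, $\|(v,\theta_\lambda)\|_*\lesssim1$. In the setting of Theorem~\ref{thm:general}, $D_\lambda\to D$ in every $L^j$, $j<\infty$.
\end{lemma}

\begin{proof}
Uniformly in $\lambda$, the difference $|c_\lambda(p+k)-c_\lambda(k)|$ is at most $\br{p+k}^{-2}+\br k^{-2}$. For $|k|>2|p|$ it is also at most $C|p|\br k^{-3}$. Summing against $\hv(k)\lesssim\br k^{-\alpha}$ gives
\[
|\theta_\lambda(p)|\lesssim\br p^{d-2-\alpha}\log(2+|p|).
\]
In the setting of Theorem~\ref{thm:general}, the same majorants give $\theta_\lambda(p)\to\theta(p)$ by dominated convergence. The two series in $\|(v,\theta_\lambda)\|_*^2$ are dominated by
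\[
\sum_k\br k^{2d-8r-2\alpha}\qquad\text{and}\qquad\sum_p\br p^{2d-4-2\alpha-4r}\log^2(2+|p|).
\]
Both converge by the choice of $r$. Dominated convergence gives $\|(v_\lambda-v,\theta_\lambda-\theta)\|_*\to0$. Since $r<1$, also $\sup_p\br p^r|c_\lambda^{1/2}-h^{-1/2}|\to0$. Now use \eqref{eq:lip}.
\end{proof}

\begin{proposition}[Uniform exponential integrability]\label{prop:stab}
Let $0\le v\in L^1$ satisfy $\hv\ge0$ and $A^{-1}\le\hv(0)\le A$. Let $\|(v,\theta)\|_*\le A$ and $c(p)\le A\br p^{-2s}$. Then $\E e^{-D[v,\theta,c]}\le C(A,\delta)$.
\end{proposition}

\begin{proof}
By Fatou's lemma we may assume that $c$ has finite support. Write $\mathcal D=e^{-\Delta_c}(V+M_\theta)$ and $u=u_c$.

\smallskip\noindent\textbf{Step 1. Shifts of the field.}
Talagrand's inequality \cite{Tal96} states that any probability measure $\nu'$ admits a coupling in which $u+f$ has law $\nu'$ and $\E\sum_p|f_p|^2/c(p)\le\cH(\nu',\mu_c)$. With the classical variational principle, this gives
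\begin{equation}\label{eq:tal}
\log\E e^{-\mathcal D(u)}\le\E\sup_f\bigl(-\mathcal D(u+f)-A^{-1}\|f\|_{H^s}^2\bigr),
\end{equation}
where $f$ ranges over functions with Fourier support in $\operatorname{supp}c$. Put $I=2V(f)$, so that $I\ge A^{-1}\|f\|_2^4$. Since $e^{-\Delta_c}$ commutes with shifts,
\[
\mathcal D(u+f)=\mathcal D(u)+\mathcal D_1+\mathcal D_2+2\operatorname{Re}\int Gu+\tfrac12I,\qquad G=(v*|f|^2)\bar f .
\]
Here $\mathcal D_j$ is homogeneous of degree $j$ in $f$, and its coefficients are Wick polynomials in $u$. Let $X_j$ be the Hilbert--Schmidt norm of these coefficients on $H^r$. Then $\E X_j^2\lesssim1$, so all moments of $X_j$ are bounded. By interpolation,
\begin{equation}\label{eq:D12}
|\mathcal D_j|\lesssim X_j\|f\|_{H^r}^j\lesssim X_j\|f\|_{H^s}^{jr/s}I^{j(1-r/s)/4},\qquad j=1,2 .
\end{equation}

\smallskip\noindent\textbf{Step 2. The cubic term.}
Since $0\le\hv\le A$, we have $\|v*|f|^2\|_2^2\le AI$, and thus $\|G\|_1\lesssim I^{3/4}$. Let $f^y=f(\cdot+y)$. Since $v\ge0$, we have $(v*|f|)^2\le A\,v*|f|^2$. Since $\hv\ge0$, we have $\int(v*|f|^2)|f^y|^2\le I$. Together these give
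\begin{align*}
\|G^y-G\|_1&\le\|f^y-f\|_2\Bigl(\|v*|f|^2\|_2+\bigl\|(v*|f|)(|f|+|f^y|)\bigr\|_2\Bigr)\\
&\lesssim|y|^s\|f\|_{H^s}I^{1/2}.
\end{align*}
Hence the Littlewood--Paley block $G_{(l)}$ at frequency $2^l$, $l\ge1$, satisfies
\[
\|G_{(l)}\|_1\lesssim\bigl(2^{-ls}\|f\|_{H^s}I^{1/2}\bigr)^{5/6}\bigl(I^{3/4}\bigr)^{1/6}.
\]
The Gaussian $u_{(l)}(x)$ has variance $O(2^{l(d-2s)})$, and $d-2s<\frac43$. By Bernstein's inequality from $L^j$ to $L^\infty$ with $j$ large, $X_3=\sup_l2^{-2l/3}\|u_{(l)}\|_\infty$ has bounded moments of all orders. As $5s/6>2/3$, we can sum over $l$:
\begin{equation}\label{eq:D3}
\Bigl|\int Gu\Bigr|\lesssim X_3\bigl(I^{3/4}+\|f\|_{H^s}^{5/6}I^{13/24}\bigr).
\end{equation}

\smallskip\noindent\textbf{Step 3. Conclusion.}
Every term in \eqref{eq:D12} and \eqref{eq:D3} has total degree less than $1$ in the pair $(\|f\|_{H^s}^2,I)$. By Young's inequality, the supremum in \eqref{eq:tal} is at most $-\mathcal D(u)+C(1+X_1+X_2+X_3)^C$. Its expectation is bounded, because $\E\mathcal D(u)=0$.
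\end{proof}

Applying the proposition to $(4v,4\theta)$ bounds $e^{-D[v,\theta,c]}$ in $L^4$. Any two such functionals $D',D''$ therefore satisfy
\begin{equation}\label{eq:explip}
\|e^{-D'}-e^{-D''}\|_{L^2}\le\|D'-D''\|_{L^4}\|e^{-D'}+e^{-D''}\|_{L^4}\lesssim\|D'-D''\|_{L^4}.
\end{equation}
In the setting of Theorem~\ref{thm:general}, Lemma~\ref{lem:theta} and Fatou's lemma then give $e^{-D}\in L^4$ and
\begin{equation}\label{eq:zconv}
e^{-D_\lambda}\to e^{-D}\ \text{ in }L^2,\qquad z_\lambda\to z .
\end{equation}

\subsection{Low-frequency localization and free-energy lower bound}

\begin{proposition}[Lower bound]\label{prop:lower}
We have $-\log(Z_\lambda/Z_0)\ge-\log z_\lambda-C\lambda^{\delta/17}$.
\end{proposition}

\begin{proof}
\textbf{Step 1. The symbol of $W_P$.}
Let $\mathcal K$ be the span of the $e_p$ with $|p|<2K$. Perform the coherent-state measurement on these modes. For a state $\Gamma$, the outcome $\phi\in\mathcal K$ has density proportional to $\br{\Omega(\phi),\Gamma_{\mathcal K}\Omega(\phi)}$, where $\Gamma_{\mathcal K}$ is the partial trace of $\Gamma$ over the other modes. This is the lower symbol of \cite{LNR15}. Its moments are the anti-normal-ordered moments of the operators $\sqrt\lambda\,a_p$, $\sqrt\lambda\,a_p^*$. Equivalently, the normal-ordered quantization of a polynomial $\Psi$ has the same expectation as $(e^{-\Delta_\lambda}\Psi)(\phi)$, where $\Delta_\lambda$ has the constant covariance $\lambda$ on $\mathcal K$.

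Let $\nu'$ be the law of $u=P\phi$ in the state $\Gamma_\lambda$. In the state $\Gamma_0$ the law of $u$ is $\mu_b$, where
\[
b(p)=\chi_p^2\,(c_\lambda(p)+\lambda),\qquad\chi_p=\chi(p/K).
\]
By monotonicity, $S\ge\cH(\nu',\mu_b)$.

The operator $W_P$ is the normal-ordered quantization of $\phi\mapsto F(P\phi)$. By \eqref{eq:F},
\[
\br{W_P}_\lambda=\int e^{-\Delta_{\lambda\chi^2}}F\d\nu'=\int e^{-\Delta_b}e^{-\Delta_{\tilde c}}(V+M_{\theta_\lambda})\d\nu',\qquad\tilde c(p)=(1-\chi_p^2)c_\lambda(p).
\]
Since $\lambda K^2\ge L^2$, we have $\sum_p\br p^2\tilde c(p)\lesssim\lambda$. By \eqref{eq:wick}, there is $\theta'$ with $\sup_p|\theta'-\theta_\lambda|\lesssim\lambda$ such that
\[
\br{W_P}_\lambda=\int e^{-\Delta_b}(V+M_{\theta'})\d\nu'+O(\lambda).
\]

\smallskip\noindent\textbf{Step 2. The classical variational principle.}
Let $\gamma=C\lambda^{\delta/3}$, with the constant of Theorem~\ref{thm:HF}, and let $D'=(1-\gamma)^{-1}D[v,\theta',b]$. By \eqref{eq:var} with $\Gamma'=\Gamma_\lambda$, Theorem~\ref{thm:HF} and Step 1,
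\begin{align*}
-\log\frac{Z_\lambda}{Z_0}&\ge(1-\gamma)\cH(\nu',\mu_b)+\int e^{-\Delta_b}(V+M_{\theta'})\d\nu'-C\gamma\\
&\ge-(1-\gamma)\log\E e^{-D'}-C\gamma .
\end{align*}
Because $b$ is supported in $\{|p|<2K\}$, we have $b(p)\lesssim\br p^{-2s}$. So Proposition~\ref{prop:stab} applies to $D'$. Furthermore,
\[
\br p^r|b^{1/2}-c_\lambda^{1/2}|\le\br p^r\bigl(\chi_p\lambda^{1/2}+(1-\chi_p)\br p^{-1}\bigr)\lesssim L\lambda^{(1-r)/2}=L\lambda^{\delta/16}.
\]
Now \eqref{eq:lip} and \eqref{eq:explip} give $|\E e^{-D'}-z_\lambda|\lesssim\lambda^{\delta/17}$. Since $1\le z_\lambda\le C$, the claim follows.
\end{proof}

\subsection{Free-energy upper bound}
Define
\[
\d\nu_\lambda=z_\lambda^{-1}e^{-F}\d\mu_{c_\lambda},\qquad\widetilde\Gamma_\lambda=\int|\Omega(u)\rangle\langle\Omega(u)|\d\nu_\lambda(u).
\]
For fixed $\lambda$ the function $F$ is bounded below, so $\widetilde\Gamma_\lambda$ has finite expectations of $\bH_0$ and $\bV$. It commutes with $\cN$, because $\nu_\lambda$ is invariant under phase rotations.

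\begin{theorem}[Comparison of free energies]\label{thm:free}
For admissible pairs,
\[
0\le\cH(\widetilde\Gamma_\lambda,\Gamma_\lambda)\le\log\frac{Z_\lambda}{Z_0}-\log z_\lambda\le C\lambda^{\delta/17}.
\]
The first two inequalities hold whenever $0\le v\in L^1$, $\hv\ge0$ and $\inf v>0$.
\end{theorem}

\begin{proof}
By \eqref{eq:coh} and monotonicity, $\cH(\widetilde\Gamma_\lambda,\Gamma_0)\le\cH(\nu_\lambda,\mu_{c_\lambda})$. Since $W$ is normal ordered, $\br{\Omega(u),W\Omega(u)}=F(u)$. Thus
\[
\cH(\widetilde\Gamma_\lambda,\Gamma_0)+\Tr(W\widetilde\Gamma_\lambda)\le\cH(\nu_\lambda,\mu_{c_\lambda})+\int F\d\nu_\lambda=-\log z_\lambda .
\]
Insert this in \eqref{eq:var}. The last inequality is Proposition~\ref{prop:lower}.
\end{proof}

Together with \eqref{eq:zconv}, this proves assertion (1) in Theorem~\ref{thm:general}. Applied to $(tv,tm)$, it also gives
\begin{equation}\label{eq:Zt}
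Z(t)\le C_tZ_0\qquad(t\ge1).
\end{equation}

\section{Convergence of density matrices}\label{sec:den}

We now prove assertion (2) in Theorem~\ref{thm:general}.

\subsection{The trial state}
For $f\in L^2$ of the Gaussian probability space, define an operator $\mathcal G_f$ on the $k$-particle space by
\[
\br{\varphi,\mathcal G_f\psi}=\E\bigl[f\,\br{\varphi,\xi^{\otimes k}}\br{\xi^{\otimes k},\psi}\bigr].
\]
Since $\|\br{\varphi,\xi^{\otimes k}}\|_{L^4}\lesssim\|\varphi\|_2$, its operator norm is at most $C_k\|f\|_{L^2}$. With $f_\lambda=z_\lambda^{-1}e^{-D_\lambda}$ and $f=z^{-1}e^{-D}$, we have
\begin{align*}
k!\lambda^k\widetilde\Gamma_\lambda^{(k)}&=(c_\lambda^{1/2})^{\otimes k}\,\mathcal G_{f_\lambda}\,(c_\lambda^{1/2})^{\otimes k},\\
\int|u^{\otimes k}\rangle\langle u^{\otimes k}|\d\nu(u)&=(h^{-1/2})^{\otimes k}\,\mathcal G_f\,(h^{-1/2})^{\otimes k}.
\end{align*}
By \eqref{eq:zconv}, $f_\lambda\to f$ in $L^2$. Moreover $c_\lambda^{1/2}\to h^{-1/2}$ in $\gS^{2p}$ for every $p>d/2$. H\"older's inequality for Schatten norms yields
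\begin{equation}\label{eq:trial}
k!\lambda^k\widetilde\Gamma_\lambda^{(k)}\longrightarrow\int|u^{\otimes k}\rangle\langle u^{\otimes k}|\d\nu(u)\qquad\text{in }\gS^p,\quad p>d/2 .
\end{equation}
It also gives $\lambda^k\Tr\widetilde\Gamma_\lambda^{(k)}\lesssim\rho_\lambda^k$.

\subsection{Comparison with the Gibbs state}
Let $O$ be a bounded self-adjoint $k$-body operator. Let $\mathbb O$ be the sum of its copies over all sets of $k$ particles, so that $\Tr(\mathbb O\Gamma)=\Tr(O\Gamma^{(k)})$. For states $\Gamma,\Gamma'$ we have
\[
\Tr\mathbb O(\Gamma-\Gamma')=\operatorname{Re}\Tr\bigl[\mathbb O(\sqrt\Gamma-\sqrt{\Gamma'})(\sqrt\Gamma+\sqrt{\Gamma'})\bigr].
\]
The Powers--St\o rmer inequality \cite{PS70} states that $\|\sqrt\Gamma-\sqrt{\Gamma'}\|_{\gS^2}^2\le\|\Gamma-\Gamma'\|_{\gS^1}$. With Pinsker's inequality and Theorem~\ref{thm:free}, we obtain
\begin{equation}\label{eq:PS}
\lambda^k\bigl|\Tr O(\Gamma_\lambda^{(k)}-\widetilde\Gamma_\lambda^{(k)})\bigr|\lesssim\lambda^{\delta/68}\Bigl(\lambda^{2k}\Tr\mathbb O^2(\Gamma_\lambda+\widetilde\Gamma_\lambda)\Bigr)^{1/2}.
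\end{equation}

\paragraph{Two dimensions.}
Use $\mathbb O^2\le\|O\|^2\cN^{2k}$, together with \eqref{eq:Ytail} and the trace bounds for the trial state. By duality,
\[
\lambda^k\|\Gamma_\lambda^{(k)}-\widetilde\Gamma_\lambda^{(k)}\|_{\gS^1}\lesssim\lambda^{\delta/68}L^{6k}\longrightarrow0 .
\]
With \eqref{eq:trial}, this proves (2) for every $p>1$.

\paragraph{Three dimensions.}
Sort the pairs of $k$-element sets in $\mathbb O^2$ by the size $j$ of their union:
\[
\Tr(\mathbb O^2\Gamma)=\sum_{j=k}^{2k}C_{k,j}\Tr\bigl[(O\otimes1_{j-k})(1_{j-k}\otimes O)\,\Gamma^{(j)}\bigr].
\]
The operator $(O\otimes1_{j-k})(1_{j-k}\otimes O)$ has Hilbert--Schmidt norm at most $\|O\|_{\gS^2}^2$, by the Cauchy--Schwarz inequality in the shared variables. Hence
\begin{equation}\label{eq:O2}
\lambda^{2k}\Tr(\mathbb O^2\Gamma)\lesssim\|O\|_{\gS^2}^2\max_{k\le j\le2k}\lambda^j\|\Gamma^{(j)}\|_{\gS^2}.
\end{equation}
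For $\widetilde\Gamma_\lambda$ the maximum is bounded, by \eqref{eq:trial}.

For $\Gamma_\lambda$ we use \eqref{eq:FK2}. First, $\lambda^j\|\Gamma_0^{(j)}\|_{\gS^2}\le\|h^{-1}\|_{\gS^2}^j$. Second, \eqref{eq:Ytail} for the pair $(tv,tm)$ gives
\[
\lambda^j\|\Gamma_{\lambda,t}^{(j)}\|_{\gS^2}\le\Tr\bigl((\lambda\cN)^j\Gamma_{\lambda,t}\bigr)\le C_{j,t}\lambda^{-j}.
\]
With \eqref{eq:Zt} it follows that $\lambda^j\|\Gamma_\lambda^{(j)}\|_{\gS^2}\le C_{j,t}\lambda^{-j/t}$ for every fixed $t>1$. By \eqref{eq:PS}, \eqref{eq:O2} and duality,
\[
\lambda^k\|\Gamma_\lambda^{(k)}-\widetilde\Gamma_\lambda^{(k)}\|_{\gS^2}\le C_{k,t}\lambda^{\delta/68-k/t}.
\]
Choose $t>68k/\delta$ and use \eqref{eq:trial} with $p=2$. This completes the proof of Theorem~\ref{thm:general}.\qed

\appendix
\section{The periodic fractional Bessel kernel and the local limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
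Let $p_t=\sum_ke^{-t|k|^2}e_k>0$ be the heat kernel. Then
\[
v_\beta=\frac1{\Gamma(\beta/2)}\int_0^\infty t^{\beta/2-1}e^{-t}p_t\d t .
\]
In particular $\inf v_\beta>0$. We check Definition~\ref{def:adm} and apply Theorem~\ref{thm:general}.

Let $d=2$ and $\beta>0$. Since $\|p_t\|_a\lesssim1+t^{1/a-1}$, we have $v_\beta\in L^a$ for some $a>1$. For small $\lambda$ we have $q'\le a$, so $gv_\beta$ is admissible with $\varepsilon=1$.

Let $d=3$ and $\beta>\frac12$, and choose $\delta$ with $\alpha=\frac12+\delta<\beta$. The translation bound follows from
\[
\|p_t(\cdot+y)-p_t\|_1\lesssim\min(1,|y|t^{-1/2})\le|y|^\alpha t^{-\alpha/2}.
\]
For $\underline v$ take the part of the integral with $t\ge\lambda$. It is of positive type, and the two required bounds follow from $p_t(0)\lesssim1+t^{-3/2}$ and $\int p_t=1$.

Finally let $d=3$ and $0<\beta\le\frac12$, with $m_\lambda$ arbitrary. The variable $D_\lambda$ is centered and lies in the sum of the second and fourth chaoses. The unconditional part of Theorem~\ref{thm:free} and the equivalence of norms give
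\[
\frac{Z_\lambda}{Z_0}\ge\E e^{-D_\lambda}\ge\E(D_\lambda)_-=\tfrac12\E|D_\lambda|\gtrsim\|D_\lambda\|_{L^2},
\]
with an absolute constant. The fourth-chaos component does not depend on $m_\lambda$. Its coefficients are nonnegative, so symmetrizing them reduces their $\ell^2$ norm by at most a fixed factor. Hence
\[
\|D_\lambda\|_{L^2}^2\gtrsim\sum_k\hv(k)^2\Bigl(\sum_pc_\lambda(p)c_\lambda(p+k)\Bigr)^2 .
\]
As $\lambda\downarrow0$, the inner sum increases to $\sum_ph(p)^{-1}h(p+k)^{-1}\gtrsim\br k^{-1}$. Since $\sum_{k\in\Z^3}\br k^{-2\beta-2}=\infty$, we get $Z_\lambda/Z_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:NZZ}]
Expanding the square shows that $W^{\rm re}-\Tr(W^{\rm re}\Gamma_0)$ equals \eqref{eq:W} with $m_\lambda=\sigma_\lambda(0)+\frac\lambda2\hv(0)$. For $\beta>d-2$ this converges to $m=\sum_k\hv(k)/h(k)<\infty$, and Theorem~\ref{thm:main} gives the first claim. Next,
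\[
\Tr(W^{\rm re}\Gamma_0)=\tfrac12\sum_p\sigma_\lambda(p)c_\lambda(p)+\tfrac\lambda2\hv(0)\rho_\lambda\longrightarrow E_*:=\frac12\sum_{k,p}\frac{\hv(k)}{h(p)h(p+k)} .
\]
The limit is finite in the cases stated. For this $m$ we have $\theta=\sigma_{1/h}$. Applying \eqref{eq:wick} to finite truncations of $1/h$ and passing to the limit gives $D+E_*=\frac12\iint v(x-y)\,\wick{|u(x)|^2}\,\wick{|u(y)|^2}\d x\d y$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:phi4}]
A nonzero continuous function of positive type has $w(0)>0$. Hence $v_\lambda\gtrsim\varepsilon^{-2}$ on a ball of radius comparable to $\varepsilon$. Also $\|v_\lambda\|_{q'}\lesssim\varepsilon^{-2/q}\le e^2$. So $v_\lambda$ is admissible, and $\hv_\lambda(k)\to g$ for every $k$. For the constant symbol $\hv=g$, the series in \eqref{eq:nu} is the limit of $g\sum_k(c_\lambda(p+k)-c_\lambda(k))=0$. Thus $\theta=m$, and Theorem~\ref{thm:general} applies.
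\end{proof}

\end{document}
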